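# Quadratic χ-binding functions are optimal for (K₂ ∪ 2K₁)-free and fork-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gyárfás asked in 1985 for the order of magnitude of the smallest χ-binding function of the graphs with no induced $K_2\cup 2K_1$. It was known to lie between $\omega^2/\log\omega$ and $\omega^2$. We prove that it is $\Theta(\omega^2)$. The same answer follows for fork-free graphs, $(P_4\cup K_1)$-free graphs and perfectly divisible graphs.

## 1. Introduction

Graphs are finite and simple, "$F$-free" refers to induced subgraphs, and logarithms are natural unless a base is shown. For a class of graphs, let $f(w)$ be the largest chromatic number of a member with clique number at most $w$.

In his study of small forbidden forests, Gyárfás [7, Section 2] raised the problem of determining the order of magnitude of $f$ for $(K_2\cup2K_1)$-free graphs. This class is contained in three other well-studied classes:

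* The $(P_4\cup K_1)$-free graphs.
* The fork-free graphs. The *fork*, or *chair*, is $K_{1,3}$ with one edge subdivided.
* Hoàng's *perfectly divisible* graphs [9]. In these, every induced subgraph with an edge can be partitioned into a perfect graph and a graph of smaller clique number.

**Previous upper bounds.** Perfectly divisible graphs satisfy $\chi\le\binom{\omega+1}2$, by induction. Every $(P_4\cup K_1)$-free graph is perfectly divisible, because a vertex and its non-neighbours induce a $P_4$-free, hence perfect, graph. For fork-free graphs, Liu, Schroeder, Wang and Yu [12] proved $\chi\le7\omega^2$. Liu, Sun, Wang, Wu and Zeng [11] recently showed that fork-free graphs are perfectly divisible, which improves this to $\binom{\omega+1}2$.

**Previous lower bounds.** To our knowledge, the best lower bound for all four classes came from complements of triangle-free graphs:
$$f(w)\ge \tfrac12\big(R(3,w+1)-1\big)\ge\big(\tfrac14-o(1)\big)\frac{w^2}{\log w}.$$
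The order here is due to Kim [10] and the constant to Hefty, Horn, King and Pfender [8].

We close the gap.

**Theorem 1.** *There is $c>0$ such that, for every sufficiently large $w$, some $(K_2\cup2K_1)$-free graph $G$ has $\omega(G)\le w$ and $\chi(G)\ge cw^2$. Consequently $f(w)=\Theta(w^2)$ for $(K_2\cup2K_1)$-free graphs, for $(P_4\cup K_1)$-free graphs, for fork-free graphs and for perfectly divisible graphs.*

This is the case $a=w$ of a more precise result.

**Theorem 2.** *Let $f(w,a)$ be the largest chromatic number of a $(K_2\cup2K_1)$-free graph with $\omega\le w$ and $\alpha\le a$. There are absolute constants $c_1,c_2>0$ such that, for large $w$ and all integers $a$ with $(\log w)^2\le a\le w$,*
$$c_1\,w^2\,\frac{\log a}{\log w}\le f(w,a)\le c_2\,w^2\,\frac{\log a}{\log w}.$$

We do not optimise constants.

**Method.** The complement of $K_2\cup2K_1$ is the *diamond* $K_4-e$. We therefore work with diamond-free graphs $H$ and with $\theta(H)=\chi(\overline H)$, the least number of cliques covering the vertices of $H$.

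Our upper bound follows the argument by which Chen [4] saved a logarithmic factor for $(P_2\cup P_3)$-free graphs. He passes to the complement, uses local occupancy to bound the order of induced subgraphs with a given clique number, and removes cliques at dyadically decreasing scales. In Section 2 we apply this to diamond-free graphs and find that each scale costs $O(w^2/\log w)$ cliques. This proves the upper bound in Theorem 2. It also constrains the parameters of any quadratic example: its cliques must have polynomial size, and the occupancy bound must be tight at a positive proportion of the scales.

Sections 3–5 construct such an example. We overlay two random structures as in [8], which builds on [3] and is related to [1]. The construction in [8] uses blow-ups, but a blow-up of a triangle contains a diamond. We replace blow-ups by randomly glued pieces of the Hermitian forms graph [2, §9.5]. Hermitian geometry and randomness were combined in a different way in [13].

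## 2. The upper bound

The following is a local occupancy estimate in the style of [14, 5, 6].

**Lemma 3.** *Let $w\ge2$ and $s\ge1$. If $H$ is diamond-free, $\alpha(H)\le w$ and $\omega(H)\le s$, then $|V(H)|\le10sw^2/\log w$.*

*Proof.* Every neighbourhood is a disjoint union of at most $w$ cliques, so the maximum degree is at most $sw$. Choose an independent set $I$ with probability proportional to $s^{-|I|}$.

Fix $v$ and condition on $I\setminus N[v]$. The neighbours of $v$ with no neighbour in this set form a disjoint union of cliques, of orders $s_i\le s$. Put $Z=\prod_i(1+s_i/s)$. Under the conditioning,
$$\Pr(v\in I)=\frac{1/s}{1/s+Z}\ge\frac1{2sZ},\qquad 
\mathbb E|I\cap N(v)|=\frac{Z}{1/s+Z}\sum_i\frac{s_i/s}{1+s_i/s}\ge\frac{\log Z}4 .$$
Considering $Z\le\sqrt w$ and $Z>\sqrt w$ separately and then averaging, we get
$$2s\sqrt w\,\Pr(v\in I)+\frac8{\log w}\,\mathbb E|I\cap N(v)|\ge1 .$$
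Summing over $v$ gives $|V(H)|\le(2s\sqrt w+8sw/\log w)\,\mathbb E|I|\le10sw^2/\log w$. ∎

Now let $H$ be diamond-free with $\alpha(H)\le w$ and $\omega(H)\le a$, and repeatedly remove a largest clique. For each $s=1,2,4,\dots$, Lemma 3 shows that at most $20w^2/\log w$ of the removed cliques have order in $(s/2,s]$. Hence
$$\theta(H)\le20(\log_2a+2)\,\frac{w^2}{\log w}.$$
This is the upper bound in Theorem 2.

Lemma 3 also shows that the counting bound $\theta(H)\ge|V(H)|/\omega(H)$ cannot prove Theorem 1.

## 3. Hermitian matrices

Let $q$ be a prime power. On $\mathbb F_{q^2}$ write $\bar z=z^q$, and let $^*$ denote the conjugate transpose. Let $V$ be the $\mathbb F_q$-space of $9\times9$ Hermitian matrices over $\mathbb F_{q^2}$. Its elements are called *points*.

For a subspace $U\le\mathbb F_{q^2}^9$, let $V_U$ be the set of points whose column space $\operatorname{col}X$ lies in $U$. If the columns of $T$ form a basis of $U$ and $j=\dim U$, then $Y\mapsto TYT^*$ is a rank-preserving bijection from the $j\times j$ Hermitian matrices to $V_U$. We call $Y$ the *coefficient matrix* in this basis. In particular $|V_U|=q^{j^2}$, and
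$$\operatorname{col}X\cap\operatorname{col}Y=0\quad\Longrightarrow\quad\operatorname{rank}(X\pm Y)=\operatorname{rank}X+\operatorname{rank}Y.\tag{1}$$

A *line* is a coset of some $V_U$ with $\dim U=1$. It has $q$ points. Each point lies on
$$g=\frac{q^{18}-1}{q^2-1}\in[q^{16},2q^{16}]$$
lines. Two distinct points are collinear exactly when their difference has rank one, and then the line through them is unique. By (1), any three pairwise collinear points lie on one line.

Let $\mathcal G$ be the group of maps $X\mapsto TXT^*+Z$, with $T$ invertible and $Z\in V$. It preserves lines and ranks of differences. It is transitive on incident point–line pairs.

Put $P=\{X\in V:X_{11}=0\}$ and $b=|P|=q^{80}$, so that $|V|=qb$. A line is *horizontal* if $X_{11}$ is constant on it. At most a $q^{-2}$ fraction of the lines through any point are horizontal. Every other line meets $P$ exactly once.

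Call points $X,Y$ *near* if $\operatorname{rank}(X-Y)\le2$. Then
$$\text{each point is near }O(g^2)\text{ points of }V\text{ and }O(g^2/q)\text{ points of }P.\tag{2}$$
Indeed, there are $O(q^{28})$ two-dimensional subspaces $U$, each with $|V_U|=q^4$. For all but $O(q^{24})$ of them, the functional $X_{11}$ is nonzero on $V_U$ and so takes each value $q^3$ times.

The next lemma says that many near pairs force a heavily occupied line.

**Lemma 4.** *Let $\mathcal X$ be a multiset of $s$ points with at most $t$ on any line, counted with multiplicity. Then $\mathcal X$ has at most $(6gt)^{1/3}s^{5/3}$ ordered near pairs.*

*Proof.* Call a set *thin* if it is covered by at most $g$ lines. A thin set contains at most $gt$ members of $\mathcal X$. All translates of the following sets are thin:

* The set of points of rank at most one.
* The set $V_U$ with $\dim U\le4$, since it has at most $q^{16}$ points.
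* The set $L_v=\{vy^*+yv^*:y\in\mathbb F_{q^2}^9\}$, for $v\ne0$.

For the last item, the $\mathbb F_q$-linear map $y\mapsto vy^*+yv^*$ vanishes on the $q$ vectors $zv$ with $z+\bar z=0$. Its image contains $\mathbb F_qvv^*$, because $z\mapsto z+\bar z$ maps onto $\mathbb F_q$. So $L_v$ is a union of at most $q^{16}$ parallel lines.

Call a triple $(X_1,X_2,X_3)$ *degenerate* if one of its three differences has rank at most one, or if $X_2-X_1$ has rank two and $X_3\in X_1+V_{\operatorname{col}(X_2-X_1)}$. There are at most $4gts^2$ degenerate ordered triples in $\mathcal X$. We claim that the points $W$ near all three members of a nondegenerate triple lie in a union of two thin sets.

*Case 1: some difference $D=X_i-X_j$ has rank at least three.* Put $U=\operatorname{col}(X_i-W)+\operatorname{col}(W-X_j)$. This space contains $\operatorname{col}D$ and has dimension at most four. If its dimension is four, then $D$ has rank four by (1). So in all cases $U=\operatorname{col}D$, and $W$ lies in the thin set $X_j+V_{\operatorname{col}D}$.

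*Case 2: all three differences have rank two.* Translate the triple to $(0,X,Y)$. The column spaces of $X$ and $Y$ are distinct, and by (1) they meet in a one-dimensional space $\langle v\rangle$. Their sum $U$ has dimension three, so $V_U$ is thin.

Suppose that $W\notin V_U$. By (1), $\operatorname{col}W$ meets both $\operatorname{col}X$ and $\operatorname{col}Y$ nontrivially. As $\operatorname{rank}W\le2$, it follows that $W$ has rank two and $\operatorname{col}W\cap U=\langle v\rangle$.

Fix a basis $v,x$ of $\operatorname{col}X$, and choose a basis $v,x'$ of $\operatorname{col}W$. Let the coefficient matrices of $X$ and $W$ be
$$\begin{pmatrix}\sigma&\beta\\\bar\beta&c\end{pmatrix},\qquad\begin{pmatrix}\sigma'&\beta'\\\bar\beta'&c'\end{pmatrix},$$
with determinants $\delta,\delta'\ne0$. The vectors $v,x,x'$ are independent and $X-W$ has rank at most two, so
$$0=\det\begin{pmatrix}\sigma-\sigma'&\beta&-\beta'\\\bar\beta&c&0\\-\bar\beta'&0&-c'\end{pmatrix}=c\delta'-c'\delta .$$
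If $c=0$, then $c'=0$ and $W\in L_v$. If $c\ne0$, the coefficient matrix of $W-(\delta/c)vv^*$ has determinant $\delta'-c'\delta/c=0$, so this point has rank at most one. Either way $W$ lies in a thin set determined by the triple. This proves the claim.

Let $d(W)$ be the number of members of $\mathcal X$ near $W$. Counting by triples gives
$$\sum_{W\in\mathcal X}d(W)^3\le4gts^2\cdot s+s^3\cdot2gt=6gts^3.$$
Hölder's inequality completes the proof. ∎

## 4. The construction

Let $q$ be large, and put
$$m=q^{100000},\qquad k=mg,\qquad A=18\cdot200^3,\qquad K=Ak.$$
Let $r$ be any integer with $(\log k)^2\le r\le q^{1/4}$, and put
$$N=r\left\lceil\frac{k^2}{b\log k}\right\rceil,\qquad n=Nb=(1+o(1))\frac{rk^2}{\log k},\qquad M=\frac{mN}r .$$
Asymptotics are as $q\to\infty$, uniformly in $r$, and "whp" means with probability $1-o(1)$. We use freely that $q^{1000}\le k^{0.01}$, that $\log k=O(\log q)$, and that $k^{1.98}\le N\le n\le k^3$.

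**Proposition 5.** *For large $q$ there is a diamond-free graph $H$ on $n$ vertices with*
$$\omega(H)\le r,\qquad\alpha(H)<3K,\qquad\theta(H)>\frac{n\log r}{10r}.$$

*Proof of the lower bound in Theorem 2, assuming Proposition 5.* Take the largest power of two $q$ for which $3K\le w$. Then $k=\Theta(w)$ and $\log q=\Theta(\log w)$. The integer $r=\min\{a,\lfloor q^{1/4}\rfloor\}$ is admissible, and $\log r=\Omega(\log a)$. The graph $\overline H$ has clique number at most $w$, independence number at most $a$, and chromatic number $\Omega(w^2\log a/\log w)$. ∎

To meet the bound of Lemma 3, each vertex should lie in about $k$ cliques of order about $r$. An average pair then has about $r\log k$ common neighbours, so placing the cliques independently would create diamonds everywhere. The geometry will concentrate all two-edge paths of one colour on a small fraction of the pairs, which we can afford to avoid.

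### Blocks

Take $n$ vertices with two partitions, *red* and *blue*, each into $N$ *blocks* of size $b$, such that
$$\text{every set of }3K\text{ vertices meets at least }K\text{ blocks of one of the colours.}\tag{3}$$
Such partitions exist. Fix the red one and choose the blue one uniformly at random. The probability that some $K$ red blocks and some $K$ blue blocks have $3K$ vertices in common is at most
$$\binom NK^2\binom{Kb}{3K}\left(\frac KN\right)^{3K}\le\big(O(b^3K/N)\big)^K<1.$$

Fix the partitions, and label the vertices of each block bijectively by the points of $P$. Thus a vertex has one block and one label in each colour. We write $\lambda(u)$ for the label of $u$ in the colour under discussion.

### Charts

For each colour independently, generate a list of $M$ independent *charts*. A chart consists of:

* $r$ independent *slots* $(B_i,\gamma_i)$, where $B_i$ is a uniform block of that colour and $\gamma_i$ is an independent uniform element of $\mathcal G$;
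* an independent fair coin for every vertex.

Slot $i$ *places* each $u\in B_i$ at the point $\gamma_i(\lambda(u))$.

Process each list in order. *Accept* a chart if its $r$ blocks are distinct and no two of them occur together in an earlier accepted chart. Two distinct blocks that occur together in an accepted chart are *linked*.

In an accepted chart $C$, each vertex $u$ of its blocks is placed at one point $p_C(u)$. Call $u$ *active in $C$* if its coin in $C$ is heads and $C$ places no other vertex at $p_C(u)$.

If $(B,\gamma)$ is a slot of an accepted chart $C$ and $u\notin B$ is active in $C$, we say that $B$ *sees* $u$ at the point $\gamma^{-1}(p_C(u))$. A block sees a given vertex through at most one chart, by the acceptance rule. It never sees a vertex at a point of $P$, since that vertex would share its position with a vertex of $B$.

A pair of distinct vertices is *closed* in a colour if

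* their blocks of that colour are equal or linked, or
* some block of that colour sees them at near points.

A pair is *forbidden* for the $j$th red chart if it is closed in red using only the first $j-1$ red charts, or closed in blue using all the blue charts. Forbidden pairs for blue charts are defined symmetrically. None of these definitions refers to edges, so there is no circularity.

### The graph

For an accepted chart $C$ and a line $\ell$, let $R(C,\ell)$ be the set of all vertices that $C$ places on $\ell$. Let $Q(C,\ell)$ consist of those active vertices of $R(C,\ell)$ that form no forbidden pair with another vertex of $R(C,\ell)$.

Let $H$ be the union of the complete graphs on the sets $Q(C,\ell)$, over both colours. Pairs within a block are forbidden, so $|Q(C,\ell)|\le r$.

**Lemma 6.** *Every edge of $H$ lies in exactly one set $Q(C,\ell)$, and every triangle lies in one such set. Hence $H$ is diamond-free, every clique of order at least two lies in some $Q(C,\ell)$, and $\omega(H)\le r$.*

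*Proof.* If a chart $C$ produces the edge $uv$, it links the blocks of $u$ and $v$. The pair is then forbidden for all later charts of the same colour and all charts of the other colour. So $C$ is unique. The line is unique because $p_C(u)\ne p_C(v)$.

Suppose that edges $zu$ and $zv$ come from charts of the same colour. The block of $z$ sees $u$ and $v$ at points collinear with $\lambda(z)$, and these two points are near. So $uv$ is closed in that colour once those charts have been processed. In particular $uv$ is not an edge of the other colour, and every triangle is monochromatic.

Consider a triangle $uvz$, and let $uv$ come from the latest chart $C$ involved. By the previous paragraph, $zu$ and $zv$ do not both come from earlier charts. So all three vertices lie in blocks of $C$. If either edge came from an earlier chart, two blocks of $C$ would already be linked, and $C$ would have been rejected.

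Thus all three edges come from $C$. The three positions are distinct and pairwise collinear, so they lie on one line $\ell$, and $u,v,z\in Q(C,\ell)$.

It follows that all common neighbours of an edge lie in the set $Q(C,\ell)$ containing that edge. This gives the remaining assertions. ∎

## 5. Proof of Proposition 5

### 5.1. Probabilistic preliminaries

We use the following form of Chernoff's bound. Let $Y_1,\dots,Y_M\in[0,D]$ be revealed in order, each with conditional expectation at most $\mu/M$ given the past. Then
$$\Pr\Big(\sum_jY_j\ge z\Big)\le e^{-z/(2D)}\qquad\text{for }z\ge4\mu.\tag{4}$$
Indeed, $e^y\le1+2y$ on $[0,1]$ gives $\mathbb E\exp(\sum_j Y_j/D)\le e^{2\mu/D}$, and Markov's inequality applies.

By the transitivity of $\mathcal G$, a random slot has these properties.

* **(S1)** It places a given vertex on a given line with probability $q/(N|V|)=1/n$.
* **(S2)** It places some vertex at a given point with probability $1/q$.
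* **(S3)** It places more than one vertex on a given line $\ell$ only if $\gamma^{-1}\ell\subseteq P$. This has probability at most $q^{-3}$, and the number placed is then $q$.

When analysing one colour, we first reveal all charts of the other colour, and then reveal the charts of our colour one per *step*. The pairs forbidden at step $j$ are known before that step, and the edges it produces are known after it.

Call step $j$ *regular* if no block occupies more than $2m$ of the slots revealed before it. The total number of slots occupied by a block is binomial with mean $m$. So whp no block occupies more than $2m$ slots, and all steps are regular. Each variable $Y_j$ below is set to zero if step $j$ is not regular or its chart is rejected.

Before a regular step, in each colour, every block is linked to at most $2mr$ blocks and every vertex is seen by at most $2mr$ blocks. If $B'$ is linked to $B$, then by (2) the block $B$ sees $O(g^2/q)$ vertices of $B'$ near any given point. Each vertex is therefore in at most
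$$2(2mr+1)b+2(2mr)^2\cdot O(g^2/q)=O(r^2k^2/q)$$
forbidden pairs. Write this bound as $\kappa n$. Then
$$\kappa=O\!\left(\frac{r\log k}q\right),\qquad r^2\kappa=o(1).\tag{5}$$

### 5.2. Independent sets contain few closed pairs

**Lemma 7.** *Whp, for every block $B$, line $\ell$ and independent set $S$ of $H$, the block $B$ sees at most $3m$ vertices of $S$ at points of $\ell$.*

*Proof.* Fix $B$ and $\ell$. If $\ell\subseteq P$, nothing is seen on $\ell$. So assume $|\ell\cap P|\le1$.

Suppose the $j$th chart $C$ has a slot $(B,\gamma)$. Let $Y_j$ count the vertices of $R(C,\gamma\ell)\setminus B$ that form a forbidden pair with another vertex of $R(C,\gamma\ell)$. If there is no such slot, put $Y_j=0$. Then $Y_j\le rq$.

Every vertex that $B$ sees on $\ell$ through $C$ either belongs to the clique $Q(C,\gamma\ell)$ or is counted by $Y_j$. So at most $1+Y_j$ of them lie in $S$. Since whp $B$ lies in at most $2m$ charts, it suffices to show that $\sum_jY_j\le m$.

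Condition on a specified slot being $(B,\gamma)$. This slot places at most one vertex on $\gamma\ell$. Consider the vertices placed on $\gamma\ell$ by another specified slot. By (S3), the expected number with a forbidden partner on $\gamma\ell$ from their own slot is at most $q^{-2}$. By (S1), the expected number with such a partner from any one different slot is at most $\kappa$. Hence
$$\mathbb E(Y_j\mid\text{past})\le\frac rN\cdot r\,(q^{-2}+r\kappa)=o(m/M).$$
By (4), $\Pr(\sum_j Y_j\ge m)\le e^{-m/(2rq)}$. There are only $k^{O(1)}$ choices of $(B,\ell)$. ∎

**Lemma 8.** *Whp, any two distinct blocks of the same colour see at most $k^{0.1}$ common vertices.*

*Proof.* Fix blocks $B,B'$. Let $Y_j\le r$ be the increase at step $j$ in the number of blocks linked to both.

If $Y_j>0$, the chart contains one of $B,B'$ together with either the other one or a block already linked to the other one. At a regular step this has probability at most $2r^2(2mr+1)/N^2$. So we may apply (4) with
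$$\mu=O(m^2r^3/N)=O(r^2b\log k)\le k^{0.01}.$$
With probability at least $1-\exp(-k^{0.05}/(2r))$ we have $\sum_jY_j\le k^{0.05}$. The blocks counted contain at most $bk^{0.05}\le k^{0.1}$ vertices. Take a union bound over $B,B'$. ∎

The next proof splits blocks according to how much of a set they see, as in [8]. The blocks that see a lot are handled by Lemma 4.

**Lemma 9.** *Whp, every independent $K$-set of $H$ contains at most $K^2/20$ closed pairs of each colour.*

*Proof.* Fix a colour and an arbitrary $K$-set $S$. Let $Y_j$ count the pairs $\{u,v\}\subseteq S$ for which at least one of the following holds.

1. The vertices $u,v$ lie in different blocks of chart $j$.
2. Some block that saw at most $k^{3/4}$ vertices of $S$ before step $j$ sees $u$ through chart $j$ and $v$ through an earlier chart, at near points.

Then $Y_j\le(rb)^2+r^2bk^{3/4}\le k^{0.8}$.

The conditional expectation of the number of pairs of the first kind is at most $K^2r^2/N^2$.

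For the second kind, there are at most $2mrK$ choices of a vertex $v\in S$ and a block $B$ that already sees it. There are at most $K$ choices of $u$, and at most $r^2$ choices of two distinct slots $i,h$. These slots contain $B$ and the block of $u$, respectively, with probability $N^{-2}$. Independently, the point $\gamma_i^{-1}\gamma_h(\lambda(u))$ is uniform in $V$. By (2), it is near the point where $B$ sees $v$ with probability $O(g^2/(qb))$.

Multiplying by $M=mN/r$, we may apply (4) with
$$\mu=O\!\left(K^2\Big(\frac{mr}N+\frac{r^2k^2}{qn}\Big)\right)=o(K^2).$$
This gives
$$\Pr\Big(\sum_jY_j\ge K^2/100\Big)\le\exp\!\big(-K^2/(200k^{0.8})\big)=o(n^{-K}).$$
So whp $\sum_jY_j<K^2/100$ for every $K$-set and both colours. Assume this, the regularity of all steps, and the conclusions of Lemmas 7 and 8.

Now let $S$ be independent. Let $S_B$ be the set of vertices of $S$ that $B$ sees at the end, and call $B$ *heavy* if $|S_B|>k^{3/4}$. Every closed pair in $S$ lies within a block, is counted by some $Y_j$, or is seen at near points by a heavy block. At most $Kb$ pairs lie within blocks.

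By Lemma 8 and inclusion–exclusion, any collection of at most $k^{0.3}$ heavy blocks satisfies
$$\sum_B|S_B|\le K+k^{0.6}k^{0.1}\le2K.$$
Since $\lfloor k^{0.3}\rfloor k^{3/4}>2K$, there are fewer than $k^{0.3}$ heavy blocks. The bound therefore holds for the sum over all of them.

For each heavy $B$, apply Lemma 4 to the multiset of points at which $B$ sees $S_B$. Lemma 7 allows $t=3m$. So the heavy blocks account for at most
$$\sum_{B\text{ heavy}}(18k)^{1/3}|S_B|^{5/3}\le(18k)^{1/3}K^{2/3}\cdot2K=\frac{K^2}{100}$$
pairs. The total is at most $Kb+K^2/50\le K^2/20$. ∎

### 5.3. The independence number

**Lemma 10.** *Whp $\alpha(H)<3K$.*

*Proof.* By (3), an independent $3K$-set contains a $K$-set whose vertices lie in distinct blocks of one colour. By symmetry, fix a $K$-set $S$ whose vertices lie in distinct red blocks.

Call red step $j$ *open* if it is regular and at most $K^2/10$ pairs of $S$ are forbidden for its chart. This is determined before the step. By Lemma 9, whp every independent $S$ has all its steps open. It therefore suffices to show that
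$$\Pr(\text{all red steps are open and none produces an edge in }S)=o(n^{-K}).\tag{6}$$

At an open step, at least $K^2/3$ pairs of $S$ are not forbidden. Fix such a pair $u,v$ and an ordered pair $i,h$ of distinct slots. Let $E$ be the event that

* $u\in B_i$ and $v\in B_h$;
* these slots place $u$ and $v$ at distinct points of some line $\ell$;
* these two slots place no other vertex on $\ell$.

The first condition has probability $N^{-2}$. Given it, the two positions are independent and uniform, so the second has probability $g(q-1)/(qb)$. Given the positions, $\gamma_i^{-1}\ell$ and $\gamma_h^{-1}\ell$ are uniform lines through $\lambda(u)$ and $\lambda(v)$. Each is horizontal with probability at most $q^{-2}$. Hence
$$\Pr(E)=(1-o(1))\frac g{bN^2}.$$

Condition on any values of these two slots for which $E$ holds. The other $r-2$ slots are still independent and uniform. We require four more conditions.

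* None of their blocks meets $S$. This fails with probability at most $rK/N$.
* The chart is accepted. The blocks of $u,v$ are distinct and unlinked, because $uv$ is not forbidden. So this fails with probability at most $r^2(2mr+1)/N$.
* None of them places a vertex at the position of $u$ or $v$. By (S2), this fails with probability at most $2r/q$.
* None of them places on $\ell$ a vertex forming a forbidden pair with $u$ or $v$. By (S1), this fails with probability at most $2r\kappa$.

All four failure probabilities are $o(1)$. If the conditions hold and the coins of $u$ and $v$ are both heads, then $uv$ is an edge.

Because of the first of the four conditions, these successful events are disjoint for different choices of the pair and the slots. So an open step produces an edge in $S$ with conditional probability at least
$$\frac{K^2}3\cdot r(r-1)\cdot\frac{(1-o(1))g}{4bN^2}\ \ge\ \rho:=\frac{K^2r^2g}{20bN^2}.$$
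The probability in (6) is at most $(1-\rho)^M\le e^{-M\rho}$, and
$$M\rho=\frac{K^2kr}{20n}=(1+o(1))\frac A{20}K\log k.$$
Since $n\le k^3$ and $A>100$, this proves (6). ∎

### 5.4. The clique cover number

The coins now supply the factor $\log r$ that counting vertices cannot give.

**Lemma 11.** *Whp $\theta(H)>J:=\lfloor n\log r/(10r)\rfloor$.*

*Proof.* Condition on all the slots, leaving the coins random. This determines which charts are accepted and all the sets $R(C,\ell)$.

Let $R'(C,\ell)$ consist of those vertices of $R(C,\ell)$ whose slot places no other vertex on $\ell$. This set does not depend on the coins and has at most $r$ elements. Every vertex of $Q(C,\ell)$ belongs to $R'(C,\ell)$ and has heads in $C$.

Suppose $H$ is covered by at most $J$ cliques. Discarding singletons and using Lemma 6, we obtain a family $\mathcal F$ of at most $J$ pairs $(C,\ell)$ whose sets $Q(C,\ell)$ miss at most $J$ vertices. There are $bg$ lines, and so at most $2Mbg=2kn/r=o(k^3)$ pairs $(C,\ell)$. Hence there are at most $k^{3J}$ possible families.

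Fix $\mathcal F$. Let $d(u)$ be the number of its members with $u\in R'(C,\ell)$, so that $\sum_ud(u)\le Jr$. The vertex $u$ is missed if its coin is tails in each of the corresponding charts. This event has probability at least $2^{-d(u)}$, and these events are independent for different $u$. By convexity, the expected number that occur is at least
$$n2^{-Jr/n}\ge nr^{-0.1}\ge2J.$$
By Chernoff's bound, $\mathcal F$ misses at most $J$ vertices with probability at most $\exp(-nr^{-0.1}/8)$.

Finally, $\log k\le\sqrt r$ gives
$$3J\log k\le nr^{-1/2}\log r=o(nr^{-0.1}).$$
A union bound over $\mathcal F$ completes the proof. ∎

Lemmas 6, 10 and 11 prove Proposition 5. Together with Section 2 this proves Theorem 2. Taking $a=w$ and using the upper bounds recalled in the introduction proves Theorem 1. ∎
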